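\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\probe}{\mathsf{probe}}

\title{Hardness of Privately Releasing Conjunctions\\ with and without Synthetic Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic task in differential privacy is to release, for every conjunction of $d$ binary attributes, the fraction of records that satisfy it. Exponential-time algorithms do this from $\poly(d)$ records, and it has been open whether polynomial time suffices. Known hardness results either restrict the algorithm, for example to output synthetic data, or concern queries designed to run a decryption procedure. Assuming pseudorandom generators of polynomial stretch in $\mathsf{NC}^0$, we show that no efficient private algorithm has vanishing error on all conjunctions. This holds for every polynomial number $n$ of records and every efficiently evaluable form of output. It holds even for $\delta=d^{1-\eta}/n$ with any fixed $\eta>0$, which is nearly tight, because publishing about $d$ random records is accurate. To trace many users, our attack borrows the use of independent sketches from Aamand, Chen, Nguyen, Silwal and Vakilian (2023).
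\end{abstract}

\section{Introduction}
In conjunction release, a curator holds $n$ records from $\{0,1\}^d$ and publishes a differentially private summary. From the summary, anyone should be able to estimate, up to error $\alpha$, the fraction of records that take given values on a given set of attributes. These fractions are also called marginals, and they are the entries of the contingency tables used in official statistics and medical research \cite{BCDKMT}. General mechanisms answer all of them once $n\ge\poly(d,1/\alpha)$ \cite{BLR,HR}, but take time exponential in $d$.

Cryptography gives two partial explanations for this running time. Ullman and Vadhan \cite{UV} showed that the task is hard if the summary must be a synthetic database. Their theorem already holds for two-way marginals, which are easy to release in other forms, so it says little about general summaries. A second line of work \cite{DNRRV,BZ,KMUZ,KMUW} rules out all efficient summaries, but for queries that decrypt ciphertexts of a traitor-tracing scheme. Closing the gap between the two is a long-standing problem, posed for example in Vadhan's survey \cite[Section 6]{Vadhan}:
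\begin{quote}
\textit{Is private release hard for a natural family of queries, such as conjunctions, when the form of the summary is unrestricted?}
\end{quote}
There is one obvious efficient summary, namely a random sample of $O(d/\alpha^2)$ records. It exposes everyone in the sample. This leads to a quantitative version of the question:
\begin{quote}
\textit{How many individuals must an efficient and accurate summary expose?}
\end{quote}

For the second question, we borrow an idea from streaming. Aamand, Chen, Nguyen, Silwal and Vakilian \cite{ACNSV} improve on CountSketch by replacing every estimate below the noise floor of the sketch with zero. They decide which items are heavy using tables independent of the one that gives the final estimate, and each table has only a constant number of rows. We use independent sketches in a similar way to trace many users. Our estimate of how much a summary depends on each record also resembles theirs in its threshold and its constant number of rows. Under a standard assumption on local pseudorandom generators, we obtain the following results.
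\begin{itemize}
\item No private algorithm releases all conjunctions with time and sample size $\poly(d,1/\alpha)$. To our knowledge, this is the first hardness result for conjunctions that applies to all efficient algorithms.
\item For small enough constant error, every efficient algorithm exposes $d^{1-\eta}$ individuals on some input. Random sampling is therefore nearly optimal.
\item The hardness extends to halfspaces, boxes, parities and hypergraph cuts. For DNF formulas with constantly many terms, it holds with error $1/3$.
\end{itemize}

\subsection{Preliminaries}
\paragraph{Notation and Privacy}
A database is a tuple $X=(x_1,\dots,x_n)$, where $x_j\in\{0,1\}^d$ is the record of user $j\in[n]=\{1,\dots,n\}$. Two databases are neighbors if they differ in one record. An algorithm $\cA$ is $(\eps,\delta)$-differentially private (DP) \cite{DMNS,DKMMN} if
\[
\Pr[\cA(X)\in Z]\le e^{\eps}\Pr[\cA(X')\in Z]+\delta
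\]
for all neighbors $X,X'$ and all sets $Z$. For a statement $\mathcal P$, we write $[\mathcal P]$ for its indicator.

\paragraph{Sanitizers and Estimation Error}
For $q:\{0,1\}^d\to\{0,1\}$, let $q(X)=\frac1n\sum_jq(x_j)$. A conjunction is an AND of literals, and it is monotone if none of them is negated. A \emph{sanitizer} maps $X$ to a \emph{summary} $S$, which is an arbitrary circuit that takes a query and returns a binary fraction in $[0,1]$. The sanitizer is \emph{$\alpha$-accurate} for a family of queries if, for every $X$, with probability at least $2/3$,
\begin{equation}\label{eq:accuracy}
|S(q)-q(X)|\le\alpha\qquad\text{for all $q$ in the family.}
\end{equation}
A procedure is \emph{efficient} if it is computed by randomized circuits of size $\poly(n,d)$. This covers every data structure that is built and queried in polynomial time. If the query procedure is randomized, one takes the median of $O(d)$ runs and stores their coins in the summary.

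\paragraph{Local Pseudorandom Generators}
Two distributions are \emph{indistinguishable} if circuits of any polynomial size tell them apart with negligible advantage, that is, advantage eventually smaller than every inverse polynomial.

\begin{assumption}\label{as:prg}
For every integer $s>1$ there are a constant $L$ and maps $G_\lambda:\{0,1\}^\lambda\to\{0,1\}^{\lambda^s}$ such that each output bit depends on at most $L$ input bits, and the output on a uniform seed is indistinguishable from a uniform string.
\end{assumption}

By composing a generator with itself, it suffices to have one local generator with output length $\lambda^{1+\Omega(1)}$. The standard candidate is Goldreich's function \cite{Goldreich}. The assumption is widely used, for example for secure computation \cite{IKOS} and obfuscation \cite{JLS}.

\subsection{Summary of Main Results and Paper Outline}
Table \ref{tbl:results} compares our bounds with earlier ones.

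\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l}
\toprule
Queries & Algorithms & Result & Reference\\ \hline
Conjunctions & Time $2^{O(d)}$ & Private with $n=\tilde O(d^{3/2}/\alpha^2)$ & \cite{HR}\\
Conjunctions & Time $\poly(n,d)$ & Private with $n=d^{O(\sqrt d\log(1/\alpha))}$ & \cite{TUV}\\
Conjunctions & Random sampling & $\delta=O(d/(\alpha^2n))$ & Folklore\\
Conjunctions & Synthetic data only & Hard & \cite{UV}\\
Conjunctions & Statistical queries only & Hard for $\alpha=o(1)$ & \cite{GHRU}\\
Cryptographic & All efficient & Hard for $\delta\ll1/n$ & \cite{KMUW}\\
\midrule
Conjunctions & All efficient & Hard for $\alpha=o(1)$, $\delta=d^{1-\eta}/n$ & Theorem \ref{thm:main}\\
$\omega(1)$-term DNF & All efficient & Hard for $\alpha=1/3$, $\delta=d^{1-\eta}/n$ & Corollary \ref{cor:other}\\
\bottomrule
\end{tabular}
\caption{The first two rows suppress the privacy parameters. The results of \cite{UV,KMUW} assume one-way functions. Ours use Assumption \ref{as:prg} and hold for all $d\le n\le\poly(d)$ and every fixed $\eta\in(0,1)$.}\label{tbl:results}
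\end{table}

\paragraph{Summary of Theoretical Results}
For every exponent $c$ we find a constant $\alpha>0$ such that $d^c$ records do not suffice for efficient private release with error $\alpha$. This excludes sample size $\psi(\alpha)\cdot d^{O(1)}$ for every function $\psi$, while exponential time needs only $\tilde O(d^{3/2}/\alpha^2)$ records. The lower bound allows $\eps=c\ln d$ and $\delta=d^{1-\eta}/n$. Random sampling achieves $\eps=0$ and $\delta=O_\alpha(d/n)$, so the exponent of $d$ in $\delta$ is the best possible.

\begin{remark}
Our constant $\alpha$ decreases as $c$ grows or $\eta$ shrinks. We do not decide whether conjunctions can be released efficiently with one fixed error, such as $0.01$, from a sufficiently large polynomial number of records. Our conjunctions also have $d^{\Omega(1)}$ literals, so the result does not cover marginals of constant order.
\end{remark}

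\paragraph{Outline of the Paper}
Section \ref{sec:single} constructs a sketch that finds one user on whom a summary depends. Section \ref{sec:many} expresses the sketch through conjunctions and uses independent copies to find many users. It also gives the matching upper bound and the extensions. Complete proofs are in the appendices.

\subsection{Related Works}
\paragraph{Private query release}
Algorithms for marginals based on learning theory, polynomial approximation and convex relaxations appear in \cite{GHRU,HRS,TUV,DNT}. Recent work obtains the square-root error rate for general queries under pure privacy \cite{Fitzsimons,Zou}. The algorithm of \cite{Zou} is polynomial in the size of the universe and the number of queries, both of which are exponential here. For cuts in graphs, a sequence of results \cite{ACDMNSX,FLPXZ,EKK} has led to a polynomial-time algorithm with small relative error and nearly linear additive error. Corollary \ref{cor:other} shows that this does not extend to general hypergraphs.

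\paragraph{Traitor tracing}
Dwork et al.\ \cite{DNRRV} connected traitor tracing \cite{CFN} with private release. The closest work to ours is that of Kowalczyk, Malkin, Ullman and Wichs \cite{KMUW}. As they do, we trace along a linear order of the users \cite{BSW}, and we use the observation of \cite{KMUZ} that security for two ciphertexts suffices, by a second moment argument. They build such a scheme from bounded-collusion functional encryption \cite{SS,GVW}. Our sketch is a scheme of the same kind, made from garbled tables \cite{Yao} and tabulation hashing. Its new feature is that decryption reads only a constant number of bits. Repeatedly tracing and excluding users is familiar from trace-and-revoke systems \cite{BW}.

\paragraph{Local generators and sketches}
Ullman \cite{Ullman} used local generators to prove hardness for constant-depth circuit queries whose size grows with $n$. The unary encoding that turns a local computation into a DNF comes from hardness of learning \cite{DS,DV}. On the streaming side, CountSketch is due to \cite{CCF}, and keeping predicted heavy items out of a sketch is due to \cite{HIKV}. From \cite{ACNSV} we take the use of independent sketches to decide which users are heavy. We do not use its analysis of Zipfian streams.

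\section{Tracing One User}\label{sec:single}
Fix an integer $c\ge1$ and a constant $\eta\in(0,1)$. Throughout, $d$ is sufficiently large and $d\le n\le d^c$. Set
\[
\lambda=\lceil d^{\eta/4}\rceil,\qquad k=\lceil4c/\eta\rceil+1,\qquad K=2k,\qquad t=6kK,\qquad N=\lceil\lambda^{1/K}\rceil .
\]
The sketch has $t$ rows of $N$ buckets. The numbers $k,K,t$ are constants, and
\begin{equation}\label{eq:params}
\lambda^k>d^c\ge n,\qquad N^K=O(\lambda),\qquad d^{6c}\le N^t\le\poly(d).
\end{equation}

\paragraph{Comparing two numbers locally}
Write each $i\in\{0,\dots,n\}$ in base $\lambda$, with digits $i_1,\dots,i_k$. Let $E=[k]\times\{0,\dots,\lambda-1\}\times\{<,=\}$, and define $u^i\in\F_2^E$ by
\[
u^i_{(b,\tau,<)}=[\tau<i_b],\qquad u^i_{(b,\tau,=)}=[\tau=i_b].
\]
User $j$ is assigned the $K$ distinct positions $(b,j_b,<)$ and $(b,j_b,=)$ for $b\in[k]$. List them in a fixed order as $e_{j,1},\dots,e_{j,K}$, and let $u|_j\in\F_2^K$ be the restriction of $u\in\F_2^E$ to them. The bits $u^i|_j$ compare $j$ and $i$ digit by digit. Hence there is a fixed $p:\F_2^K\to\F_2$ with $p(u^i|_j)=[j\le i]$ for all $i$ and $j$.

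Let $\cT$ be the family of $K$-element subsets of $[t]$. Since $p$ is a polynomial of degree at most $K$, each monomial of $p(v+w_1+\dots+w_t)$ involves at most $K$ of the vectors $w_\rho\in\F_2^K$. Grouping the monomials gives polynomials $p_T$ with
\begin{equation}\label{eq:split}
p(v+w_1+\dots+w_t)=\sum_{T\in\cT}p_T\big(v,(w_\rho)_{\rho\in T}\big).
\end{equation}

\paragraph{The sketch}
Each user receives a table of bits indexed by
\[
I=\{(T,\ba,v): T\in\cT,\ \ba\in[N]^T,\ v\in\F_2^K\}.
\]
We have $|I|=O(\lambda)$ and $n|I|\le\lambda^{k+2}$. Let $G$ be the generator $G_\lambda$ of Assumption \ref{as:prg} for $s=k+2$, truncated so that its output bits are indexed by $[n]\times I$. Let $L$ be its locality. For $h\in[N]^t$, let $h_T$ be its restriction to $T$. All arithmetic in Algorithm \ref{alg:sketch} is over $\F_2$.

\begin{algorithm}[ht]
\caption{Building one sketch}\label{alg:sketch}
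\begin{algorithmic}[1]
\State For each row $\rho\in[t]$ and bucket $a\in[N]$, draw a uniform \emph{pad} $\pi_{\rho,a}\in\F_2^E$.
\State For each $j,\rho,a$, draw a \emph{mask} $(z_{j,\rho,a}(T))_{T\in\cT:\,\rho\in T}$, uniform among vectors with sum $0$.
\State For each \emph{name} $\nu=(T,\ba,e,\beta)$, where $T\in\cT$, $\ba\in[N]^T$, $e\in E$ and $\beta\in\F_2$, draw a uniform \emph{seed} $s[\nu]\in\{0,1\}^\lambda$. All draws are independent.
\State Define the \emph{table} $\Gamma_j$ of user $j$. Its entry at $\iota=(T,\ba,v)\in I$ is
\[
\Gamma_j[\iota]=p_T\big(v,(\pi_{\rho,\ba_\rho}|_j)_{\rho\in T}\big)+\sum_{\rho\in T}z_{j,\rho,\ba_\rho}(T)+\sum_{m=1}^KG\big(s[T,\ba,e_{j,m},v_m]\big)_{j,\iota}.
\]
\State For $i\in\{0,\dots,n\}$ and $h\in[N]^t$, put $\bar u=u^i+\sum_{\rho}\pi_{\rho,h_\rho}$ and define
\[
\probe(i,h)=\Big(h,\ \bar u,\ \big(s[T,h_T,e,\bar u_e]\big)_{T\in\cT,\,e\in E}\Big).
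\]
\end{algorithmic}
\end{algorithm}

Given $\probe(i,h)$, the holder of $\Gamma_j$ can compute $[j\le i]$ (Lemma \ref{lem:decode}). A \emph{decoder} is a circuit $\Phi$ that maps probes to binary fractions in $[0,1]$. Algorithm \ref{alg:estimate} estimates the influence of each user on a decoder. It is efficient, since there are only polynomially many probes.

\begin{algorithm}[ht]
\caption{Thresholded influence estimation}\label{alg:estimate}
\begin{algorithmic}[1]
\State \textbf{Input:} A sketch and a decoder $\Phi$
\State $P(i)\gets N^{-t}\sum_{h\in[N]^t}\Phi(\probe(i,h))$ for $i=0,\dots,n$
\For{$j=1$ to $n$}
\State $f_j\gets P(j)-P(j-1)$
\State $\hat f_j\gets0$ if $f_j<1/(5n)$, and $\hat f_j\gets f_j$ otherwise
\EndFor
\State \textbf{Return} $(\hat f_1,\dots,\hat f_n)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:single}
Under Assumption \ref{as:prg}, Algorithm \ref{alg:estimate} has the following properties.
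\begin{enumerate}
\item[(a)] If $P(n)-P(0)\ge1/5$, then $\hat f_j\ne0$ for some $j$.
\item[(b)] Fix $j\in[n]$. If $\Phi$ is produced by an efficient procedure whose only input is $(\Gamma_{j'})_{j'\ne j}$, then $\E[f_j^2]\le2d^{-6c}$ and $\Pr[\hat f_j\ne0]\le50d^{-4c}$.
\end{enumerate}
\end{theorem}

\paragraph{Algorithm and Proof Intuition:}
A probe selects one bucket in each row. If two probes differ in even one row, then the pads of that row hide their indices. The masks of that row hide everything a user could learn from the two probes, apart from the two comparison bits. So a decoder built without $\Gamma_j$ cannot tell index $j$ from index $j-1$, even on a pair of probes. Its $f_j$ is then an average of $N^t$ almost uncorrelated terms, and the noise floor is about $N^{-t/2}$. Thresholding turns this noise into an exact zero.

Every additional row increases the number of bits that a user reads, and hence lowers the error $\alpha$ that we can tolerate. This is why we use a constant number of wide rows. The proof is in Appendix \ref{app:single}.

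\section{Tracing Many Users with Conjunctions}\label{sec:many}
Let $R=\lceil5d^{1-\eta}\rceil$ and $Q=20R$, so that $Q\le n$. Put user $j$ in group $g(j)=1+(j\bmod Q)$. Each group has at most $2n/Q$ users. We use $R$ independent sketches, and we mask the tables so that any group can be removed from any sketch.

\begin{algorithm}[ht]
\caption{Building the database}\label{alg:data}
\begin{algorithmic}[1]
\For{$r=1$ to $R$}
\State Run Algorithm \ref{alg:sketch} with fresh randomness, obtaining tables $\Gamma_{r,j}$ and probes $\probe_r(i,h)$
\State Draw an independent uniform \emph{group seed} $\sigma_{r,g}\in\{0,1\}^\lambda$ for each $g\in[Q]$
\State $W_{r,j}[\iota]\gets\Gamma_{r,j}[\iota]+G(\sigma_{r,g(j)})_{j,\iota}$ over $\F_2$, for all $j\in[n]$ and $\iota\in I$
\EndFor
\State Encode $j$ and $(W_{r,j})_{r\in[R]}$ as a record $x_j$ by Lemma \ref{lem:encode}
\State \textbf{Return} $X=(x_1,\dots,x_n)$
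\end{algorithmic}
\end{algorithm}

A \emph{request} consists of a number $r\in[R]$, a probe of sketch $r$, a set $B\subseteq[Q]$ of removed groups, and the group seeds $(\sigma_{r,g})_{g\notin B}$.

\begin{lemma}\label{lem:encode}
There are a constant $M$, a set $\cO\subseteq\{0,1\}^M$ and two efficient deterministic maps with the following property. The first takes $j$ and $(W_{r,j})_{r\in[R]}$ to a record $x_j\in\{0,1\}^d$. The second takes a request to monotone conjunctions $(q_o)_{o\in\cO}$. If the request contains $\probe_r(i,h)$ and $B$, then for all $j\in[n]$,
\[
\sum_{o\in\cO}q_o(x_j)=[\,j\le i\text{ and }g(j)\notin B\,],
\]
where the sum is over the integers.
\end{lemma}

\begin{algorithm}[ht]
\caption{Tracing with removal of heavy users}\label{alg:trace}
\begin{algorithmic}[1]
\State \textbf{Input:} A summary $S$ and the random choices of Algorithm \ref{alg:data}
\State $B_1\gets\emptyset$
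\For{$r=1$ to $R$}
\State Let $\Phi_r$ be the decoder that extends a probe to a request using $r$, $B_r$ and $(\sigma_{r,g})_{g\notin B_r}$, and returns $\min\{1,\sum_{o\in\cO}S(q_o)\}$
\State $(\hat f_{r,1},\dots,\hat f_{r,n})\gets$ the output of Algorithm \ref{alg:estimate} on sketch $r$ and $\Phi_r$
\If{$\hat f_{r,j}\ne0$ for some $j$}
\State Accuse the least such $j$ and set $B_{r+1}\gets B_r\cup\{g(j)\}$
\Else
\State $B_{r+1}\gets B_r$
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Suppose Assumption \ref{as:prg} holds. For every integer $c\ge1$ and every $\eta\in(0,1)$ there is a constant $\alpha>0$ such that the following holds for every efficient sanitizer $\cA$, all sufficiently large $d$, and all $d\le n\le d^c$. If $\cA$ is $\alpha$-accurate for monotone conjunctions on databases in $(\{0,1\}^d)^n$, then it is not
\[
\big(c\ln d,\ d^{1-\eta}/n\big)\text{-DP}
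\]
on these databases. This remains true if \eqref{eq:accuracy} is only required with probability $1/2$.
\end{theorem}

\paragraph{Algorithm and Proof Intuition:}
The answers of an accurate summary rise from near $0$ to near $1$ as $i$ goes from $0$ to $n$. Some user therefore has influence above the noise floor. The first $r-1$ sketches act as a heavy-hitter oracle for sketch $r$, from which the groups of the users already found are removed. Their estimates are then rounded to zero, so sketch $r$ finds someone new.

Independence between the sketches is essential. Finding a heavy user takes many probes, whereas a sketch is only secure against two, so $B_r$ must be computed without probing sketch $r$. After $R$ stages we have accused $R$ different users, while privacy allows only about $\delta n$. The proof is in Appendix \ref{app:many}.

\subsection{A Matching Upper Bound}\label{sec:upper}
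The following folklore bound shows that $d^{1-\eta}$ in Theorem \ref{thm:main} cannot be replaced by any function that is $\omega(d)$.

\begin{lemma}\label{lem:sample}
For every constant $\alpha>0$ there is an efficient sanitizer that is $\alpha$-accurate for conjunctions and $(0,\lceil(d+1)/\alpha^2\rceil/n)$-DP.
\end{lemma}

\subsection{Other Query Families}\label{sec:other}
\begin{corollary}\label{cor:other}
Under Assumption \ref{as:prg}, the following statements hold.
\begin{enumerate}
\item[(a)] Theorem \ref{thm:main}, with success probability $2/3$, also holds for halfspaces, for axis-parallel boxes and for parities.
\item[(b)] For all $c$ and $\eta$ there is a constant $s$ such that the conclusion of Theorem \ref{thm:main} holds for DNF formulas with at most $s$ terms and $\alpha=1/3$.
\item[(c)] For every integer $c\ge1$ there is $\gamma>0$ such that the following task has no efficient $(1,1/n)$-DP algorithm. The records are the $n$ hyperedges of a hypergraph on $d+2$ vertices, with repetitions allowed. With probability $2/3$, the summary must give every cut size $\mathrm{cut}(J)$ within $\gamma\cdot\mathrm{cut}(J)+d^c$.
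\end{enumerate}
\end{corollary}

\begin{thebibliography}{99}\small
\bibitem{ACDMNSX} A. Aamand, J. Y. Chen, M. Dalirrooyfard, S. Mitrovi\'c, Y. Nevmyvaka, S. Silwal, Y. Xu. Breaking the $n^{1.5}$ additive error barrier for private and efficient graph sparsification via private expander decomposition. ICML 2025.
\bibitem{ACNSV} A. Aamand, J. Y. Chen, H. L. Nguyen, S. Silwal, A. Vakilian. Improved frequency estimation algorithms with and without predictions. NeurIPS 2023.
\bibitem{BCDKMT} B. Barak, K. Chaudhuri, C. Dwork, S. Kale, F. McSherry, K. Talwar. Privacy, accuracy, and consistency too: a holistic solution to contingency table release. PODS 2007.
\bibitem{BLR} A. Blum, K. Ligett, A. Roth. A learning theory approach to non-interactive database privacy. STOC 2008.
\bibitem{BSW} D. Boneh, A. Sahai, B. Waters. Fully collusion resistant traitor tracing with short ciphertexts and private keys. EUROCRYPT 2006.
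\bibitem{BW} D. Boneh, B. Waters. A fully collusion resistant broadcast, trace, and revoke system. CCS 2006.
\bibitem{BZ} D. Boneh, M. Zhandry. Multiparty key exchange, efficient traitor tracing, and more from indistinguishability obfuscation. CRYPTO 2014.
\bibitem{CCF} M. Charikar, K. Chen, M. Farach-Colton. Finding frequent items in data streams. ICALP 2002.
\bibitem{CFN} B. Chor, A. Fiat, M. Naor. Tracing traitors. CRYPTO 1994.
\bibitem{DS} A. Daniely, S. Shalev-Shwartz. Complexity theoretic limitations on learning DNF's. COLT 2016.
\bibitem{DV} A. Daniely, G. Vardi. From local pseudorandom generators to hardness of learning. COLT 2021.
\bibitem{DKMMN} C. Dwork, K. Kenthapadi, F. McSherry, I. Mironov, M. Naor. Our data, ourselves: privacy via distributed noise generation. EUROCRYPT 2006.
\bibitem{DMNS} C. Dwork, F. McSherry, K. Nissim, A. Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.
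\bibitem{DNRRV} C. Dwork, M. Naor, O. Reingold, G. Rothblum, S. Vadhan. On the complexity of differentially private data release. STOC 2009.
\bibitem{DNT} C. Dwork, A. Nikolov, K. Talwar. Efficient algorithms for privately releasing marginals via convex relaxations. Discrete Comput. Geom., 2015.
\bibitem{EKK} M. Eli\'a\v{s}, G. Kamath, J. Kulkarni, G. Z. Li, J. Liu, S. Mahabadi, P. Peng, J. Tarnawski, H. Xu, Z. Zou. Polynomial-time differentially private synthetic graph release with nearly-linear additive error. arXiv:2611.06670, 2026.
\bibitem{FLPXZ} C. Fan, J. Liu, P. Peng, H. Xu, Z. Zou. Private approximation of graph spectra and cuts via spectral amplifiers. arXiv:2607.18846, 2026.
\bibitem{Fitzsimons} J. Fitzsimons. Pure-DP statistical query release at the conjectured square-root rate. arXiv:2607.20418, 2026.
\bibitem{Goldreich} O. Goldreich. Candidate one-way functions based on expander graphs. ECCC TR00-090, 2000.
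\bibitem{GVW} S. Gorbunov, V. Vaikuntanathan, H. Wee. Functional encryption with bounded collusions via multi-party computation. CRYPTO 2012.
\bibitem{GHRU} A. Gupta, M. Hardt, A. Roth, J. Ullman. Privately releasing conjunctions and the statistical query barrier. STOC 2011.
\bibitem{HR} M. Hardt, G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.
\bibitem{HRS} M. Hardt, G. Rothblum, R. Servedio. Private data release via learning thresholds. SODA 2012.
\bibitem{HIKV} C.-Y. Hsu, P. Indyk, D. Katabi, A. Vakilian. Learning-based frequency estimation algorithms. ICLR 2019.
\bibitem{IKOS} Y. Ishai, E. Kushilevitz, R. Ostrovsky, A. Sahai. Cryptography with constant computational overhead. STOC 2008.
\bibitem{JLS} A. Jain, H. Lin, A. Sahai. Indistinguishability obfuscation from well-founded assumptions. STOC 2021.
\bibitem{KMUW} L. Kowalczyk, T. Malkin, J. Ullman, D. Wichs. Hardness of non-interactive differential privacy from one-way functions. CRYPTO 2018.
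\bibitem{KMUZ} L. Kowalczyk, T. Malkin, J. Ullman, M. Zhandry. Strong hardness of privacy from weak traitor tracing. TCC 2016-B.
\bibitem{SS} A. Sahai, H. Seyalioglu. Worry-free encryption: functional encryption with public keys. CCS 2010.
\bibitem{TUV} J. Thaler, J. Ullman, S. Vadhan. Faster algorithms for privately releasing marginals. ICALP 2012.
\bibitem{Ullman} J. Ullman. Answering $n^{2+o(1)}$ counting queries with differential privacy is hard. STOC 2013.
\bibitem{UV} J. Ullman, S. Vadhan. PCPs and the hardness of generating private synthetic data. TCC 2011.
\bibitem{Vadhan} S. Vadhan. The complexity of differential privacy. In \emph{Tutorials on the Foundations of Cryptography}, Springer, 2017.
\bibitem{Yao} A. C. Yao. How to generate and exchange secrets. FOCS 1986.
\bibitem{Zou} Z. Zou. Pure differentially private query release via Laplace input smoothing. arXiv:2611.04721, 2026.
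\end{thebibliography}

\appendix
\section{Organization of the Appendix}
Appendix \ref{app:single} analyzes one sketch and proves Theorem \ref{thm:single}. Appendix \ref{app:many} proves Lemma \ref{lem:encode} and Theorem \ref{thm:main}. Appendix \ref{app:rest} contains the proofs for Sections \ref{sec:upper} and \ref{sec:other}.

\paragraph{Notation}
Hidden constants depend on $c$, $\eta$ and $L$. Since $\lambda$, $d$ and $n$ are polynomially related, ``polynomial'' and ``negligible'' mean the same for all three. Assumption \ref{as:prg} concerns non-uniform circuits. Hence, for each polynomial size bound, a single negligible function bounds the advantage of all circuits of that size. In particular, our estimates are uniform in $n$, $j$, $r$ and the choice of buckets.

\section{Proof of Theorem \ref{thm:single}}\label{app:single}
We first check that users can read probes.

\begin{lemma}\label{lem:decode}
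Let $\bar u$ be the vector in $\probe(i,h)$. For $j\in[n]$, put $v=\bar u|_j$ and $\iota_T=(T,h_T,v)$. Then, over $\F_2$,
\begin{equation}\label{eq:decode}
\sum_{T\in\cT}\Big(\Gamma_j[\iota_T]+\sum_{m=1}^KG\big(s[T,h_T,e_{j,m},v_m]\big)_{j,\iota_T}\Big)=[j\le i].
\end{equation}
Every seed in this formula is part of the probe.
\end{lemma}
\begin{proof}
The seeds are in the probe because $v_m=\bar u_{e_{j,m}}$. Substitute the definition of $\Gamma_j$. The outputs of $G$ cancel, and the masks contribute $\sum_\rho\sum_{T\ni\rho}z_{j,\rho,h_\rho}(T)=0$. By \eqref{eq:split}, what remains is
\[
p\Big(v+\sum_\rho\pi_{\rho,h_\rho}|_j\Big)=p(u^i|_j)=[j\le i].\qedhere
\]
\end{proof}

The next lemma plays the role that pairwise independence plays in the analysis of CountSketch.

\begin{lemma}\label{lem:two}
Fix $j\in[n]$ and distinct $h,h'\in[N]^t$. For $i,i'\in\{j-1,j\}$, let
\[
V_{i,i'}=\big((\Gamma_{j'})_{j'\ne j},\ \probe(i,h),\ \probe(i',h')\big).
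\]
The four distributions $V_{i,i'}$ are indistinguishable.
\end{lemma}
\begin{proof}
Let $\bar u$ and $\bar u'$ be the vectors in the two probes. Call a name $(T,\ba,e,\beta)$ \emph{released} if its seed is part of one of the probes, that is, if $(\ba,\beta)=(h_T,\bar u_e)$ or $(\ba,\beta)=(h'_T,\bar u'_e)$. For every name $\nu$, draw an independent uniform string $U_\nu\in\{0,1\}^{[n]\times I}$. Define $V^*_{i,i'}$ like $V_{i,i'}$, but use $U_\nu$ in place of $G(s[\nu])$ for every unreleased $\nu$.

Once the pads are fixed, the set of unreleased names is fixed. Their seeds are independent and uniform, and they enter $V_{i,i'}$ only through their images under $G$. There are $O(\lambda^2)$ names. Replacing the images one at a time shows that $V_{i,i'}$ and $V^*_{i,i'}$ are indistinguishable. It remains to prove that the distribution of $V^*_{i,i'}$ does not depend on $(i,i')$.

Choose a row $\rho^*$ with $h_{\rho^*}\ne h'_{\rho^*}$. Let $\Omega$ consist of
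\begin{itemize}
\item all seeds, and the strings $U_\nu$ for names $\nu=(T,\ba,e,\beta)$ with $\rho^*\notin T$;
\item all pads and masks of rows other than $\rho^*$;
\item the vectors $\bar u$ and $\bar u'$.
\end{itemize}
The pad $\pi_{\rho^*,h_{\rho^*}}$ is a summand of $\bar u$, and the different pad $\pi_{\rho^*,h'_{\rho^*}}$ is a summand of $\bar u'$. So $(\bar u,\bar u')$ is uniform and independent of the rest of $\Omega$, and the distribution of $\Omega$ does not depend on $(i,i')$. Both probes, the set of released names and all table entries with $\rho^*\notin T$ are functions of $\Omega$ that do not involve $(i,i')$.

Condition on $\Omega$ and consider the entries with $\rho^*\in T$. For these sets, $h_T\ne h'_T$. Call the entries $\Gamma_{j'}[T,h_T,\bar u|_{j'}]$ and $\Gamma_{j'}[T,h'_T,\bar u'|_{j'}]$ \emph{open}, and call the others \emph{closed}.

\medskip\noindent\textbf{Case 1: closed entries.}
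Let $\Gamma_{j'}[\iota]$ be closed, with $\iota=(T,\ba,v)$. It uses the $K$ distinct names $(T,\ba,e_{j',m},v_m)$, and we claim that one of them is unreleased. If $\ba\notin\{h_T,h'_T\}$, then all of them are. If $\ba=h_T$, then $\ba\ne h'_T$ and $v_m\ne\bar u_{e_{j',m}}$ for some $m$, so that name is unreleased. The case $\ba=h'_T$ is symmetric.

For this unreleased name $\nu$, the bit $(U_\nu)_{j',\iota}$ is independent of $\Omega$. It is added once to this entry and appears nowhere else. Thus the closed entries are uniform and independent, also when conditioned on all open entries.

\medskip\noindent\textbf{Case 2: open entries.}
For $j'\ne j$, consider the vector
\[
\big(\Gamma_{j'}[T,h_T,\bar u|_{j'}]\big)_{T\ni\rho^*}.
\]
It uses only released names. The pad $\pi_{\rho^*,h_{\rho^*}}$ is determined by $\Omega$ and $i$. So the vector equals the mask $z_{j',\rho^*,h_{\rho^*}}$ plus a vector determined by $\Omega$ and $i$. It is therefore uniform among all vectors with a certain sum.

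Identity \eqref{eq:decode} involves only released names, so it still holds in $V^*_{i,i'}$. It shows that this sum is $[j'\le i]$ plus a function of $\Omega$ that does not involve $(i,i')$. Since $j'\ne j$, the bit $[j'\le i]$ is the same for $i=j-1$ and $i=j$.

The same argument applies to the second probe, with the mask $z_{j',\rho^*,h'_{\rho^*}}$. All these masks are independent, across users and across the two probes.

\medskip\noindent
In both cases the conditional distribution given $\Omega$ does not depend on $(i,i')$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Part (a) follows from $\sum_jf_j=P(n)-P(0)$. For part (b), let
\[
D(h)=\Phi(\probe(j,h))-\Phi(\probe(j-1,h))\in[-1,1],
\]
so that $f_j=N^{-t}\sum_hD(h)$. Fix $h\ne h'$, and for $i,i'\in\{j-1,j\}$ put
\[
\mu_{i,i'}=\E\big[\Phi(\probe(i,h))\cdot\Phi(\probe(i',h'))\big].
\]
Consider the efficient test that, on input $V_{i,i'}$, builds $\Phi$ from the tables, evaluates it on both probes, and accepts with probability equal to the product. It accepts with probability $\mu_{i,i'}$. By Lemma \ref{lem:two}, these four numbers differ negligibly. Hence
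\[
\E[D(h)D(h')]=\mu_{j,j}-\mu_{j,j-1}-\mu_{j-1,j}+\mu_{j-1,j-1}
\]
is negligible. Separating the terms with $h=h'$ and using \eqref{eq:params}, we get
\[
\E[f_j^2]=N^{-2t}\sum_{h,h'}\E[D(h)D(h')]\le N^{-t}+d^{-\omega(1)}\le2d^{-6c}.
\]
By Markov's inequality, $\Pr[\hat f_j\ne0]\le25n^2\cdot2d^{-6c}\le50d^{-4c}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{app:many}
\subsection{Encoding requests as conjunctions}
\begin{proof}[Proof of Lemma \ref{lem:encode}]
Write a request as $(r,h,y)$, where $y$ is a bit string with the following fixed layout:
\begin{itemize}
\item the vector $\bar u$;
\item for each $(T,e)\in\cT\times E$, a slot holding $s[T,h_T,e,\bar u_e]$;
\item for each $g\in[Q]$, the flag $[g\in B]$, and a slot holding $\sigma_{r,g}$ if $g\notin B$ and $0^\lambda$ otherwise.
\end{itemize}
Its length is $Y=O(\lambda^2+Q\lambda)$. A \emph{pointer} is a vector in $\{0,1\}^Y$ with a single $1$, which marks a position of $y$.

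\paragraph{The records}
The output bit $G(\cdot)_{j,\iota}$ is a predicate applied to $L$ positions of the seed. The record of user $j$ contains, in a layout common to all users:
\begin{enumerate}
\item the bits $W_{r,j}[\iota]$ for all $r\in[R]$ and $\iota\in I$;
\item $K+1$ pointers, to the bits of $\bar u|_j$ and to the flag of $g(j)$;
\item for each $\iota=(T,\ba,v)\in I$, the truth table of the predicate of $G(\cdot)_{j,\iota}$, and $(K+1)L$ pointers. These mark the $L$ positions that the predicate reads within each of the slots $(T,e_{j,1}),\dots,(T,e_{j,K})$ and within the slot of $g(j)$.
\end{enumerate}
Items 2 and 3 depend only on $j$ and $G$, and they serve all $R$ sketches. The total length is
\[
O(R\lambda+\lambda Y)=O(\lambda^3+R\lambda^2)=O(d^{3\eta/4}+d^{1-\eta/2})=o(d).
\]
We append the complement of every bit and pad with zeros to length $d$. On these records, a negated literal can be replaced by an unnegated one, so it suffices to construct general conjunctions.

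\paragraph{The observations}
Given $(r,h,y)$, we make the following observations about a record. First, we observe the bits of $y$ marked by the pointers in item 2. Next, for every $T\in\cT$ and every $v\in\F_2^K$, we put $\iota=(T,h_T,v)$. We observe $W_{r,j}[\iota]$, the truth table stored for $\iota$, and the bits of $y$ marked by the pointers stored for $\iota$. The number of observed bits is the constant
\[
M=K+1+\binom tK2^K\big(1+2^L+(K+1)L\big).
\]

Define a function $F$ of these $M$ bits as follows. If the flag is $1$, return $0$. Otherwise let $v=\bar u|_j$. For each $T$, take $\iota=(T,h_T,v)$, apply its predicate to each of the $K+1$ observed $L$-tuples, and add the results to $W_{r,j}[\iota]$. Return the sum over $T$, in $\F_2$. The function $F$ is the same for all users and requests.

If $g(j)\notin B$, the last of the $K+1$ evaluations equals $G(\sigma_{r,g(j)})_{j,\iota}$, and adding it turns $W_{r,j}[\iota]$ into $\Gamma_{r,j}[\iota]$. Then $F$ computes the left side of \eqref{eq:decode}. So in all cases $F$ returns $[j\le i\text{ and }g(j)\notin B]$.

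\paragraph{The conjunctions}
The statement that a given observation equals $\beta\in\{0,1\}$ is a conjunction in the bits of the record, and this conjunction is determined by the request. For a stored bit, it is one literal. For the bit of $y$ marked by a pointer $\xi$, it is
\[
\bigwedge_{b\in[Y]:\ y_b\ne\beta}\neg\xi_b .
\]
For $o\in\{0,1\}^M$, let $q_o$ be the AND of the $M$ conjunctions stating that the observations equal $o$. Each $x_j$ satisfies exactly one $q_o$. The lemma follows with $\cO=F^{-1}(1)$.
\end{proof}

\subsection{Absent and removed users}
Fix an efficient sanitizer $\cA$. Let $X$ be the output of Algorithm \ref{alg:data}, and let $X^{-j}$ be $X$ with $x_j$ replaced by $0^d$. We will use the following fact: $B_r$ is efficiently computable from $S$ and the random choices made in iterations $1,\dots,r-1$ of Algorithm \ref{alg:data}.

\begin{lemma}\label{lem:light}
Fix $r\in[R]$ and $j\in[n]$, and run Algorithm \ref{alg:trace} on a summary $S$.
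\begin{enumerate}
\item[(a)] If $S=\cA(X^{-j})$, then $\Pr[\hat f_{r,j}\ne0]\le50d^{-4c}$.
\item[(b)] If $S=\cA(X)$, then $\Pr[g(j)\in B_r\text{ and }\hat f_{r,j}\ne0]\le51d^{-4c}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the following efficient procedure with input $(\Gamma_{r,j'})_{j'\ne j}$. It draws all sketches other than sketch $r$, and all group seeds, including those of sketch $r$. It builds $X^{-j}$, runs $\cA$, computes $B_r$ and outputs $\Phi_r$. The joint distribution of sketch $r$ and this decoder is the same as in the statement. Theorem \ref{thm:single}(b) gives the bound.

(b) Let $\sigma=\sigma_{r,g(j)}$. The database uses $\sigma$ only through $G(\sigma)$, and hence so do $S$ and $B_r$. If $g(j)\in B_r$, then the requests made by $\Phi_r$ do not contain $\sigma$. So an efficient test that is given $G(\sigma)$ can draw all other randomness itself and decide whether the event in (b) occurs. Replacing $G(\sigma)$ by a uniform string $U$ therefore changes the probability of the event negligibly.

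After this replacement, the bits $U_{j,\iota}$ occur only in $W_{r,j}$. Thus $W_{r,j}$ is uniform and independent of the sketches, the other group seeds and all other masked tables. Now modify the procedure from (a). It draws $W_{r,j}$ uniformly, uses uniform bits to mask the other tables of group $g(j)$ in sketch $r$, and runs $\cA$ on the full database. It outputs $\Phi_r$ if $g(j)\in B_r$, and the constant decoder $0$ otherwise.

This procedure does not use $\Gamma_{r,j}$, and it reproduces the modified experiment. The event in (b) occurs exactly when Algorithm \ref{alg:estimate}, run on the decoder it outputs, gives user $j$ a nonzero estimate. By Theorem \ref{thm:single}(b), this has probability at most $50d^{-4c}$. Adding the negligible change proves (b).
\end{proof}

\subsection{Counting the accused users}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha=2^{-M}/3$, which does not depend on $\cA$. Suppose that $\cA$ satisfies \eqref{eq:accuracy} with probability at least $1/2$ on every database. Suppose also that it is $(\eps,\delta)$-DP with $\eps=c\ln d$ and $\delta=d^{1-\eta}/n$. Let $H$ be the set of users accused by Algorithm \ref{alg:trace} on $S=\cA(X)$. We bound $\E|H|$ in two ways.

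\paragraph{Lower bound}
Suppose that \eqref{eq:accuracy} holds. It covers all monotone conjunctions, including those chosen after seeing $S$. By Lemma \ref{lem:encode}, for all $r$, $i$ and $h$,
\begin{equation}\label{eq:decoder}
\Big|\Phi_r(\probe_r(i,h))-\frac{|\{j\in[n]:j\le i,\ g(j)\notin B_r\}|}{n}\Big|\le2^M\alpha=\frac13 .
\end{equation}
The groups in $B_r$ contain at most $R\cdot2n/Q=n/10$ users. So in every stage,
\[
P(n)-P(0)\ge\frac9{10}-\frac23>\frac15 .
\]
By Theorem \ref{thm:single}(a), every stage accuses a user.

By Lemma \ref{lem:light}(b) and a union bound, the probability that some stage $r$ accuses a user $j$ with $g(j)\in B_r$ is at most $51Rnd^{-4c}=o(1)$. Outside this event, no user is accused twice. Thus $|H|=R$ with probability at least $1/2-o(1)$, and
\begin{equation}\label{eq:lower}
\E|H|\ge R/3 .
\end{equation}

\paragraph{Upper bound}
Fix $j$ and the random choices of Algorithm \ref{alg:data}. Then $X$ and $X^{-j}$ are fixed neighbors, and the summaries on which Algorithm \ref{alg:trace} accuses $j$ form a fixed set. Apply differential privacy to this set and average over the random choices. By Lemma \ref{lem:light}(a) and a union bound over the stages,
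\[
\Pr[j\in H]\le e^{\eps}\cdot50Rd^{-4c}+\delta .
\]
Summing over the $n\le d^c$ users gives
\[
\E|H|\le50Rd^{-2c}+d^{1-\eta}\le\big(o(1)+\tfrac15\big)R .
\]
For large $d$, this contradicts \eqref{eq:lower}.
\end{proof}

\section{Omitted Proofs of Sections \ref{sec:upper} and \ref{sec:other}}\label{app:rest}
\begin{proof}[Proof of Lemma \ref{lem:sample}]
Draw $m=\lceil(d+1)/\alpha^2\rceil$ users uniformly with replacement, and answer each query by its average on their records. There are $3^d$ satisfiable conjunctions. By Hoeffding's inequality, some answer has error above $\alpha$ with probability at most $2\cdot3^de^{-2\alpha^2m}\le2e^{-2}<1/3$. With the same draws, two neighbors give the same summary unless the user on whom they differ is drawn. This happens with probability at most $m/n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:other}]
For $J\subseteq[d]$, write $q_J(x)=\prod_{b\in J}x(b)$, where $x(b)$ is attribute $b$ of the record $x$.

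(a) On $\{0,1\}^d$, the conjunction $q_J$ is both a box and the halfspace $\sum_{b\in J}x(b)\ge|J|$. For parities, let $\chi_J(x)=\sum_{b\in J}x(b)\bmod2$. Expanding $\prod_{b\in J}(1-(-1)^{x(b)})/2$ and averaging over the records gives
\[
q_J(X)=\E_Z\Big[(-1)^{|Z\cap J|}\big(1-2\chi_{Z\cap J}(X)\big)\Big],
\]
where $Z$ is a uniform subset of $[d]$. Let $\alpha$ be the constant of Theorem \ref{thm:main}. Draw $O(d/\alpha^2)$ sets $Z$ independently of the data. By Hoeffding's inequality and a union bound, with probability at least $5/6$ their average is within $\alpha/3$ of the expectation for all $J$. Now substitute the answers of an $(\alpha/3)$-accurate sanitizer for parities, and clip to $[0,1]$. This answers all monotone conjunctions within $\alpha$ with probability at least $1/2$. It preserves efficiency and privacy, so Theorem \ref{thm:main} applies.

(b) By Lemma \ref{lem:encode}, the formula $\bigvee_{o\in\cO}q_o$ agrees with $\sum_{o\in\cO}q_o$ on every record of $X$. It has at most $s=2^M$ terms. In Algorithm \ref{alg:trace}, let $\Phi_r$ return $S(\bigvee_{o\in\cO}q_o)$. A summary with error $1/3$ then satisfies the bound of $1/3$ in \eqref{eq:decoder}, which was the only use of accuracy.

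(c) Let $\alpha$ be the constant of Theorem \ref{thm:main} for exponent $c+1$ and $\eta=1/2$. Take $n=d^{c+1}$ and $\gamma=\alpha/2$. Map a record $x$ to the hyperedge $\{b\in[d]:x(b)=0\}\cup\{d+1,d+2\}$. A set $J\subseteq[d]$ cuts this hyperedge exactly when $q_J(x)=0$, so $\mathrm{cut}(J)=n(1-q_J(X))$. An algorithm for the stated task would therefore answer all monotone conjunctions within $\gamma+1/d\le\alpha$. Since $(1,1/n)$-DP implies $((c+1)\ln d,\sqrt d/n)$-DP, this contradicts Theorem \ref{thm:main}.
\end{proof}

\end{document}
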